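\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem*{theoremA}{Theorem A}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\h}{\mathfrak h}
\newcommand{\Sc}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[Infinite cascades for generalized Benjamin--Ono equations]{Infinite cascades and Arnold diffusion for generalized Benjamin--Ono equations on the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

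\begin{abstract}
We construct a smooth solution of a generalized Benjamin--Ono equation on the circle whose Sobolev norms tend to infinity. The equation is autonomous, Hamiltonian and translation invariant. Its nonlinearity is a $C^\infty$ function of $u$, arbitrarily close to the integrable one. Given $\sigma>1/2$, the solution stays small in $H^\sigma$ forever and diverges in every $H^s$ with $s>\sigma$. In finite regularity, the same holds for the explicit nonlinearity $-u^2+\lambda(u-c)_+^p$ and for every $\lambda\neq0$, and the actions drift by an amount independent of $\lambda$. The perturbation acts only during rare and short collisions, and we use the free flights between them to steer the actions.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The stability theory of Hamiltonian PDEs on the circle no longer needs external parameters. Rational normal forms control the Sobolev norms of most small solutions for arbitrarily long polynomial times. This was proved in \cite{BFG} for nonlinear Schr\"odinger equations, and by Bernier and Gr\'ebert \cite{BG} for generalized Korteweg--de Vries and Benjamin--Ono equations. A Nekhoroshev theorem holds near finite gap tori for some perturbations of the Benjamin--Ono equation \cite{BaG}, and infinite dimensional invariant tori have been constructed \cite{BGR,BP,Hua}. Each of these results leaves out some initial data or stops at a finite time.

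Two classical questions concern what is left out. The first is due to Bourgain \cite{Bou00}: can a single solution have unbounded Sobolev norms? The second is whether Arnold diffusion \cite{Arn} occurs in perturbations of integrable PDEs. We refer to \cite{GuK} for the perturbation theory of such equations and its open problems.

Growth by an arbitrarily large finite factor is known for the cubic Schr\"odinger equation on $\T^2$ \cite{CKSTT}. Unbounded orbits were first obtained for specially built nonlocal models \cite{Bou96,Han}, and on the waveguide $\R\times\T^2$ \cite{HPTV}. Very recently, Chen \cite{Che} found, for each finite $s>1$, a solution of the cubic equation on $\T^2$ with data in $H^s$ whose $H^s$ norm tends to infinity. His construction uses rectangles of resonant frequencies, which do not exist in dimension one. On the circle, unbounded orbits are known for equations without dispersion: the Szeg\H o equation \cite{GG} and the half-wave equation (see the introduction of \cite{Che}). We know of no example for an autonomous dispersive Hamiltonian equation on the circle with a smooth local nonlinearity.

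In this paper we give such examples, and answer both questions, for the generalized Benjamin--Ono equation on $\T=\R/2\pi\Z$,
\begin{equation}\label{gBO}\tag{gBO}
\partial_tu=\partial_x\big(|\partial_x|u+f(u)\big),\qquad f(u)=-u^2+g(u).
\end{equation}
We denote by $\dot H^s$ the Sobolev space of real functions of zero average, and by $\|\cdot\|_s$ its norm. When $g=0$, \eqref{gBO} is the Benjamin--Ono equation. It is integrable, its actions $I_k(u)$, $k\ge1$, are conserved, and all its Sobolev norms stay bounded \cite{GK,GKT1}.

\begin{theorem}\label{thm1}
Let $\sigma>1/2$, let $r>\sigma$ be an integer and let $\eps>0$. There exist $g\in C_c^\infty(\R)$, vanishing near the origin, with $\|g\|_{C^r}\le\eps$, and a solution $u\in C^\infty([0,\infty)\times\T)$ of \eqref{gBO} of zero average such that
\begin{equation}\label{small}
\|u(0)\|_r\le\eps,\qquad \sup_{t\ge0}\|u(t)\|_\sigma\le\eps,
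\end{equation}
and, for every $s>\sigma$,
\begin{equation}\label{grow}
\lim_{t\to+\infty}\|u(t)\|_s=+\infty .
\end{equation}
\end{theorem}

The function $g$ of Theorem \ref{thm1} is produced by the proof. If finite smoothness is allowed, it can be prescribed, and so can its size.

\begin{theorem}\label{thm2}
Let $\sigma,r,\eps$ be as above. There exist $p_0$ and $c_0>0$ such that, for every integer $p\ge p_0$, every $c\in(0,c_0)$ and every $\lambda\in\R\setminus\{0\}$, equation \eqref{gBO} with
\[
f(u)=-u^2+\lambda\,(u-c)_+^p
\]
has a solution $u\in C([0,\infty);\dot H^r)$ satisfying \eqref{small}, and \eqref{grow} for all $s\in(\sigma,r]$. Moreover, there are an index $k$ and a number $d>0$, both independent of $\lambda$, such that
\[
\lim_{t\to+\infty}I_k(u(t))-I_k(u(0))\ge d .
\]
\end{theorem}

Let $\mathcal G$ be the Fr\'echet space of the functions $g\in C^\infty(\R)$ whose Taylor series at the origin vanishes. Theorem \ref{thm1} implies that instability is the rule in this class.

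\begin{corollary}\label{cor}
For $g$ in a residual subset of $\mathcal G$, the following holds. For all $s>1/2$, $r\ge 1$ and $K>0$, \eqref{gBO} has a smooth solution of zero average on some interval $[0,T]$ with $\|u(0)\|_r<1/K$ and $\|u(T)\|_s>K$.
\end{corollary}

The idea of driving diffusion with a small ``lens'' placed in a flat torus is due to Kaloshin and Levi \cite{KL} (see also \cite{KLS}). That a large dimension makes diffusion easier was shown by Bourgain and Kaloshin \cite{BK}. To carry these ideas over to \eqref{gBO} and to infinite times, we face two new problems:
\begin{itemize}
\item a local perturbation excites all the modes, whereas only finitely many of them can be steered;
\item the solution has to reach higher and higher frequencies, which forces the lens to shrink to a point and the number of steered modes to go to infinity.
\end{itemize}

\section{Strategy of proof and overview of difficulties}

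\subsection{Hamiltonian setting and Birkhoff coordinates}
Let $F$ be the primitive of $g$ vanishing at $0$, and set
\[
H(u)=\frac1{2\pi}\int_\T\Big(\frac12u|\partial_x|u-\frac13u^3\Big)dx,\quad P(u)=\frac1{4\pi}\int_\T u^2dx,\quad \mathcal F(u)=\frac1{2\pi}\int_\T F(u)\,dx .
\]
Equation \eqref{gBO} reads $\partial_tu=\partial_x\nabla(H+\mathcal F)$. It conserves $P$ and $H+\mathcal F$.

Let $\h^s$ be the space of complex sequences with $|Z|_s^2:=\sum_{k\ge1}k^{2s+1}|Z_k|^2<\infty$. We write
\[
Z_k=\sqrt{I_k}\,e^{i\theta_k},\qquad s_k=\sum_{j\ge k}I_j .
\]
Let $\Pi$ be the projection on the nonnegative Fourier modes, $D=-i\partial_x$ and $\langle a|b\rangle=\frac1{2\pi}\int_\T a\bar b$. The Lax operator is $L_u=D-\Pi(u\,\cdot)$, acting on $\Pi L^2$. We use the following results of G\'erard, Kappeler and Topalov. Our coordinates are the opposites of theirs.

\begin{theoremA}[\cite{GK,GKT1,GKT2}]
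There is a map $\Phi$, with $\Phi(0)=0$ and inverse $\Psi$, such that:
\begin{enumerate}
\item For each $s\ge0$, $\Phi:\dot H^s\to\h^s$ is a real analytic diffeomorphism, and $\Phi,\Psi$ map bounded sets to bounded sets.
\item $\Phi$ is canonical: $\partial_tu=\partial_x\nabla G$ becomes $\dot Z_k=i\partial_{\bar Z_k}(G\circ\Psi)$.
\item $P\circ\Psi=\sum_k kI_k$ and $H\circ\Psi=\sum_kk^2I_k-\sum_ks_k^2$.
\item The eigenvalues of $L_u$ are $\lambda_k=k-s_{k+1}$, $k\ge0$. There is an orthonormal eigenbasis $(f_k)$ with $\langle f_{k+1}|e^{ix}f_k\rangle>0$, $\langle1|f_0\rangle=\sqrt{\varkappa_0}$ and $\langle1|f_k\rangle=-\sqrt{\varkappa_k}Z_k$ for $k\geq1$, where
\[
\varkappa_0=\prod_{j\ge1}\Big(1-\frac{I_j}{\lambda_j-\lambda_0}\Big),\qquad \varkappa_k=\frac1{\lambda_k-\lambda_0}\prod_{j\ge1,\,j\ne k}\Big(1-\frac{I_j}{\lambda_j-\lambda_k}\Big).
\]
Moreover $f_{k+1}=e^{ix}f_k$ if $I_{k+1}=0$, and
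\begin{equation}\label{shift}
(\lambda_j-\lambda_k-1)\langle f_j|e^{ix}f_k\rangle=-\langle f_j|1\rangle\langle u|e^{ix}f_k\rangle .
\end{equation}
\end{enumerate}
\end{theoremA}

In these coordinates the Benjamin--Ono flow is $(\phi_0^tZ)_k=e^{it\omega_k}Z_k$, with $\omega_k=\partial_{I_k}H$, and space translations are $(\tau_xZ)_k=e^{ikx}Z_k$. The map $\phi_0^t$ is smooth on each $\h^s$. Setting $\omega_0=0$ and $\nu_k=\omega_k-\omega_{k-1}$, we have
\begin{equation}\label{nu}
\begin{gathered}
\nu_k=2k-1-2s_k,\qquad \nu_{k+1}-\nu_k=2(1+I_k),\\
P=\sum_k s_k,\qquad H=\frac14\sum_k\big((2k-1)^2-\nu_k^2\big).
\end{gathered}
\end{equation}
Bounded sets of $\dot H^{s+1}$ and $\h^{s+1}$ are relatively compact in $\dot H^s$ and $\h^s$. Hence the derivatives of $\Phi$ and $\Psi$ in the topology of index $s$ are bounded near such sets. We use this fact without further mention.

We also use the classical local theory of \eqref{gBO} in $\dot H^s$, for integers $s\geq2$. Since $\partial_x|\partial_x|$ is skew-adjoint, it is the same as for a scalar conservation law \cite[Chapter 16]{Tay}. In particular
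\begin{equation}\label{energy}
\tfrac{d}{dt}\|u\|_s\le C(\|u\|_{W^{1,\infty}})\|u\|_s,\qquad \tfrac{d}{dt}\|u-u'\|_s\le C(\|u\|_{s+1},\|u'\|_{s+1})\|u-u'\|_s .
\end{equation}

\subsection{Overview of difficulties}

\subsubsection{Flights and collisions}
Our function $F$ vanishes on $(-\infty,c]$, so \eqref{gBO} is exactly integrable while $\max_xu<c$. Consider a torus with $n$ nonzero actions on which the maximum of $u$ is $c+\eta$, with $\eta$ small. The level $c$ is crossed only when the $n$ phases are almost aligned. We call this event a \emph{collision}. It changes the actions by an amount of order $\kappa\approx |F(c+\eta)|$, in a direction determined by the phases.

If $n$ is large, there are free \emph{flights} between collisions that last as long as $\kappa^{-10}$. Because of the twist, a tiny change of the actions before such a flight lets us choose the phases at the next collision. In this way we steer the first $n$ actions along a prescribed path.

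\subsubsection{The tail}
The modes $k>n$ form the \emph{tail}. About $\kappa^{-1}$ collisions are needed to move the actions, and each one may change the tail by $\kappa\eta^{-C}$. A direct estimate is therefore useless.

We exploit the choice among many flights with the same endpoint phases. By \eqref{nu}, passing from one flight to another rotates the tail along a fixed one-parameter group. The first order change of the quadratic form $V$ that generates this group is the derivative of a periodic function along it. So one of the flights does not increase $V$, up to small errors. A modified energy then controls the high Sobolev norms of the tail.

\subsubsection{Infinite times}
It is hard to take control of a new mode, but easy to release a mode that has been made very small. We therefore build the solution backward in time. We start from a state with many excited modes and a very small $\eta$. We alternately increase $\eta$ and empty a block of modes into the tail. Compactness and reversibility then give the theorems.

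\subsection{Comments on Theorems \ref{thm1} and \ref{thm2}}
\begin{itemize}
\item The conservation laws bound the $\dot H^{1/2}$ norm of our solutions, so the range $\sigma>1/2$ is optimal up to the endpoint.
\item In both theorems $I_k(u(t))\to I_k^*$ for all $k\ge4$, where $\sum k^{2s+1}I_k^*<\infty$ exactly when $s\le\sigma$. The actions thus converge, one by one, to those of a rough torus.
\item The nonlinearity is analytic near the origin, as in \cite{BG}, but there it has no cubic term. It is not analytic at $u=c$, and the proof relies on this. We do not obtain unbounded orbits for polynomial $f$.
\item The proof gives no rate of growth.
\item The control of the tail uses that $H$ is quadratic in the actions. We make no claim for perturbations of the Korteweg--de Vries equation.
\end{itemize}

\subsection{Outline of the work}
In Section \ref{s3} we describe the maximum of $u$ on a finite gap torus and choose the limiting actions. Section \ref{s4} studies one collision. In Section \ref{s5} we construct the flights and steer the actions. The main results are proved in Section \ref{s6}. Two computations are postponed to the Appendix.

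\subsection{Notations}
We write $\|x\|_\Z$ for the distance from $x$ to $\Z$, and we set $\mathbf k=(1,2,\dots,n)$ and $\one=(1,\dots,1)\in\R^n$. A vector $Y\in\R^n$ is decomposed as $Y=\bar Y\one+Y^\perp$, with $Y^\perp$ orthogonal to $\one$. We denote by $\mathrm d$ the difference operator, $(\mathrm d\theta)_k=\theta_k-\theta_{k-1}$ with $\theta_0=0$. Thus $\mathrm d\mathbf k=\one$ and $\mathrm d\omega=\nu$.

\section{Geometry of the finite gap tori}\label{s3}

Let $I$ be a finitely supported sequence of actions. We set
\[
a_k=\sqrt{kI_k},\qquad \mathfrak a=\sum_ka_k,\qquad A(v)=\sum_ka_kv_k^2,\qquad h(\theta)=\Psi\big((\sqrt{I_k}e^{i\theta_k})_k\big)(0).
\]
The value at $x$ of the function with angles $\theta$ is $h(\theta+x\mathbf k)$. The next lemma is proved in Section \ref{app1}.

\begin{lemma}\label{height}
If $\mathfrak a$ is smaller than an absolute constant, then $h$ is even, $h(0)=2\mathfrak a+O(\mathfrak a^2)$ and, with absolute constants,
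\[
h(0)-h(\theta)\simeq\sum_ka_k(1-\cos\theta_k),\qquad -\nabla^2h(0)[v,v]\simeq A(v),
\]
\[
|\nabla^3h(\theta)[v,v,w]|\lesssim A(v)|w|_{\infty},\qquad |\nabla^3h(\theta)[v,w,w]|\lesssim A(v)^{1/2}|w|_\infty^2 .
\]
\end{lemma}

Hence $M(I):=\Psi(\sqrt I)(0)$ is the maximum of $u$ over the torus. From now on $\sigma>1/2$ is fixed, so that $\mathfrak a\lesssim_\sigma|\sqrt I|_\sigma$. We use the first three actions to keep $H$, $P$ and $M$ at prescribed values.

\begin{lemma}\label{three}
There are $\delta_0,c_0>0$ with the following property. For each $c\in(0,c_0)$ there are $H_0\in\R$ and $P_0\in\mathbb Q$ such that, if $|y|\le\delta_0c$ and $(I_k)_{k\ge4}$ is finitely supported with $\sum_{k\ge4} k^{2\sigma+1}I_k\le\delta_0c^2$, the system
\[
H=H_0,\qquad P=P_0,\qquad M=c+y
\]
has a solution $(I_1,I_2,I_3)\in[c^2/100,c^2/50]^3$. It depends smoothly on $y$ and $(\sqrt{I_k})_{k\ge4}$.
\end{lemma}

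\begin{proof}
Write $\sqrt{I_k}=\epsilon\varrho_k$. The map $(\varrho,\epsilon)\mapsto(P/\epsilon^2,H/\epsilon^2,M/\epsilon)$ is analytic near $\epsilon=0$, $\varrho=(1,1,1,0,\dots)\in\h^\sigma$. At $\epsilon=0$ it equals $(\sum k\varrho_k^2,\sum k^2\varrho_k^2,2\sum\sqrt k\varrho_k)$. Its Jacobian in $(\varrho_1,\varrho_2,\varrho_3)$ at this point is $8(6+2\sqrt3-6\sqrt2)\ne0$.

Choose $\epsilon$ with $\epsilon^2\in\mathbb Q$ and $c/\epsilon$ close to $2(1+\sqrt2+\sqrt3)$. Set $P_0=6\epsilon^2$ and $H_0=14\epsilon^2$, and apply the implicit function theorem.
\end{proof}

For small actions, the Jacobian matrix of $(P,H)$ in $(I_1,I_2)$ is close to a fixed invertible matrix. So the equations $H=H_0$, $P=P_0$ determine $(I_1,I_2)$ as a smooth function of the other actions, for the norm $\sum k^2|I_k|$. Given $J=(I_3,\dots,I_n)$, we denote by $I^0(J)$ the sequence obtained in this way when $I_k=0$ for $k>n$.

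\begin{lemma}\label{target}
Let $c\in(0,c_0)$ and $n_0,r\geq 1$. There are positive numbers $(I_k^*)_{k\ge4}$ such that
\[
\sum_{k\ge4}k^{2\sigma+1}I_k^*\le\delta_0c^2,\qquad\sum_{4\le k\le n_0}k^{2r+1}I_k^*\le c^2,\qquad\sum_{k\ge4}k^{2s+1}I_k^*=\infty\quad\text{for all }s>\sigma,
\]
and such that, setting $\xi_k=(1+I_k^*)/(1+I_7^*)$, for all $j\ge1$ and $n'\ge9$,
\begin{equation}\label{dio}
\Big\|j\,\frac{1+I_5^*}{1+I_4^*}\Big\|_\Z\gtrsim j^{-2},\qquad \max_{8\le k<n'}\|j\xi_k\|_\Z\gtrsim_{n'}j^{-2/(n'-8)} .
\end{equation}
\end{lemma}

\begin{proof}
Draw the $I_k^*$ independently and uniformly in $[\iota_k,2\iota_k]$. Here $\iota_k$ is a small constant times $k^{-2\sigma-2}(\log k)^{-2}$, further reduced for $k\le n_0$. By the Borel--Cantelli lemma, \eqref{dio} holds almost surely.
\end{proof}

\section{The collisions}\label{s4}

\subsection{Setting}\label{setting}
In this section and the next we fix $c$, $H_0$, $P_0$ and $I^*$ as above, and integers
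\[
S\ge1000,\qquad\bar\alpha\ge1,\qquad n>n'\ge100\bar\alpha+8 .
\]
There are four small parameters. They are the depth $\eta$ of the collisions, their strength $\kappa$, a lower bound $\mu$ for the first $n$ actions, and the size $\rho$ of the tail. We assume
\begin{equation}\label{par}
\mu\le\eta,\qquad\rho\le\mu^B,\qquad\eta^{\bar\alpha}\le\kappa\le\rho^{10},
\end{equation}
and we set $\rho_1=\rho^{0.99}$. We assume that $F=0$ on $(-\infty,c]$, that $F$ is $C^{S+10}$, that $F'$ does not change sign on $[c,c+5\eta]$, and that
\begin{equation}\label{F}
\begin{aligned}
|F^{(j)}|&\lesssim\kappa\,\eta^{-j}|\log\eta|^j&&\text{on }[c,c+5\eta],\quad j\le S+10,\\
|F'|&\gtrsim\kappa/\eta&&\text{on }[c+\eta/4,c+5\eta].
\end{aligned}
\end{equation}

The following convention is essential. \emph{Implicit constants may depend on the fixed data and on the constants in \eqref{F}, but not on $\eta,\kappa,\mu,\rho$. Exponents denoted by $C,C_0,C_1$ depend only on $S$. All statements hold for $B$ larger than some $B(S)\geq S$, and for $\eta$ below a threshold depending on the fixed data.} In particular, implicit constants can be absorbed in a factor $\mu^{-1}$.

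The \emph{tail} of $Z$ is $z=(Z_k)_{k>n}$. We measure it by
\[
V=\sum_{k>n}\beta_kI_k,\quad\text{where }\beta_k=(k-n)\Big(k+\frac{2P_0}n\Big),\qquad\text{and}\qquad V_S=\sum_{k>n}\lambda_k^{2S+2}\varkappa_kI_k .
\]
We have $V\simeq|z|_{1/2}^2$ and $V_S\simeq|z|_S^2$. All the states we meet belong to $\h^{S+2}$, although no bound in this space is used.

\begin{definition}\label{near}
A vector $J=(I_3,\dots,I_n)$ is \emph{admissible} if
\begin{itemize}
\item $I_k=I_k^*$ for $4\le k\le n'$, and $\mu\le I_k\le I_k^*$ for $n'<k\le n$;
\item the first three terms of $I^0(J)$ lie in $[c^2/200,c^2]$;
\item $\eta/2\le M(I^0(J))-c\le3\eta$.
\end{itemize}
A state $Z$ is \emph{controlled} if $V\le\rho^2$, $V_S\le1$, and its first $n$ actions are within $\rho$ of $I^0(J)$ for some admissible $J$. It is \emph{aligned} if moreover $|\theta_k|\le\eta$ for $k\le n$.
\end{definition}

By interpolation, a controlled state satisfies $|z|_6\le\rho_1$. It is therefore $O(\rho_1)$-close in $\h^6$ to the finite gap state with actions $I^0(J)$ and the same angles. Since $a_k\gtrsim1$ for $k\le n'$, Lemma \ref{height} gives the following.

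\begin{lemma}\label{where}
Let $Z$ be controlled. Then $\Psi(Z)\le c+3\eta+O(\rho_1)$. If $\Psi(Z)(x)\ge c-\eta$, then $\theta_k+kx=O(\sqrt\eta)$ modulo $2\pi$ for $k\le n'$, and hence
\begin{equation}\label{second}
\theta_{k+1}-2\theta_k+\theta_{k-1}=O(\sqrt\eta)\pmod{2\pi},\qquad 1\le k<n'.
\end{equation}
\end{lemma}

By \eqref{nu}, the angle in \eqref{second} rotates at the speed $2(1+I_k)$, which is close to $2$. So, for aligned $Z$, $|t|\le1$ and $|x|\le\pi$,
\begin{equation}\label{support}
\Psi(\phi_0^tZ)(x)\ge c-\eta\quad\Longrightarrow\quad|t|+|x|\lesssim\sqrt\eta .
\end{equation}

\subsection{The collision map}
In this section we cut $F$ off between $c+4\eta$ and $c+5\eta$, so that $\|F\|_{C^{S+10}}\le\kappa\mu^{-C}$. We will see that this does not affect aligned states. Given $Z$, let $u$ solve \eqref{gBO} with $u(-1)=\Psi(\phi_0^{-1}Z)$. We set
\[
\widetilde Z(t)=\phi_0^{-t}\Phi(u(t)),\qquad\Sc(Z)=\widetilde Z(1),\qquad W(Z)=\int_{-1}^1\mathcal F\big(\Psi(\phi_0^tZ)\big)\,dt .
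\]

\begin{proposition}\label{coll}
\begin{enumerate}
\item[(i)] Let $5\le s\le S+1$. For $Z$ in a bounded subset of $\h^s$, the solution $u$ is bounded in $\dot H^s$ on $[-1,1]$, and $|\widetilde Z(t)-Z|_{s-1}\le\kappa\mu^{-C}$.
\item[(ii)] On bounded subsets of $\h^5$, $\Sc$ is $O(1)$-Lipschitz for $|\cdot|_3$, and $\Sc-\mathrm{id}$ is $\kappa\mu^{-C}$-Lipschitz from $|\cdot|_3$ to $|\cdot|_2$. Moreover
\begin{equation}\label{kick}
I_k(\Sc Z)=I_k(Z)-\partial_{\theta_k}W(Z)+\mathcal E_k(Z),
\end{equation}
where $\mathcal E$, as a map from $|\cdot|_3$ to the norm $\sum k^2|\mathcal E_k|$, has size and Lipschitz constant at most $\kappa^2\mu^{-C}$. The derivatives of $W$ in $\h^1$ of order at most $4$ are bounded by $\kappa\mu^{-C}$ in a fixed $\h^1$-neighborhood of such a set.
\item[(iii)] If $Z$ is aligned, then $u<c+4\eta$ on $[-1,1]$ and $u(\pm1)<c$. Hence $u$ solves the equation without cut-off, and $\Sc$ preserves $H(Z)$ and $P(Z)$.
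\end{enumerate}
\end{proposition}

\begin{proof}
We have $\partial_t\widetilde Z=X_t(\widetilde Z)$, where $X_t$ is the Hamiltonian vector field of $\mathcal F\circ\Psi\circ\phi_0^t$. It is the image of $\partial_xF'(u)$ under the differential of $\phi_0^{-t}\circ\Phi$. So $X_t$ maps $\h^{s}$ to $\h^{s-1}$, and it is bounded by $\kappa\mu^{-C}$ on bounded sets. The same bound holds for its first two derivatives from $\h^3$ to $\h^2$ and from $\h^2$ to $\h^1$, on bounded subsets of $\h^5$.

As long as $\|u\|_3$ is bounded, $|\widetilde Z(t)-Z|_2\le\kappa\mu^{-C}$. This bounds $\|u\|_{W^{1,\infty}}$ independently of the bound assumed on $\|u\|_3$. By \eqref{energy}, a bootstrap gives (i).

By \eqref{energy} again, $Z\mapsto\widetilde Z(t)$ is $O(1)$-Lipschitz for $|\cdot|_3$. Thus $\widetilde Z(t)-Z=\int_{-1}^tX_{t'}(\widetilde Z(t'))dt'$ is $\kappa\mu^{-C}$-Lipschitz from $|\cdot|_3$ to $|\cdot|_2$. Next,
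\[
\Sc(Z)=Z+\int_{-1}^1X_t(Z)\,dt+\int_{-1}^1\big(X_t(\widetilde Z(t))-X_t(Z)\big)dt .
\]
The first integral is the Hamiltonian vector field of $W$. The second has size and Lipschitz constant at most $\kappa^2\mu^{-C}$ from $|\cdot|_3$ to $|\cdot|_1$. Taking squared moduli gives \eqref{kick}. The bounds on $W$ hold because $\mathcal F$ is smooth on $\dot H^1$.

Finally, (iii) follows from (i), Lemma \ref{where} and \eqref{support}, since $\mathcal F(u(\pm1))=0$.
\end{proof}

The next lemma says that a collision can push $(I_3,\dots,I_n)$ in any direction. We write $\psi=(\theta_3,\dots,\theta_n)$.

\begin{lemma}\label{lens}
Let $J$ be admissible. At the state with actions $I^0(J)$ and zero angles, $\partial_\psi W=0$, and the matrix $\mathcal B=-\partial_\psi^2W$ satisfies $\|\mathcal B^{-1}\|\le\kappa^{-1}\mu^{-C}$.
\end{lemma}

\begin{proof}
On this torus $W(\theta)=\frac1{2\pi}\iint F(h(\theta+t\omega+x\mathbf k))\,dx\,dt$. This function is even. By \eqref{support}, near $\theta=0$ it is invariant under translation along $E=\mathrm{span}(\omega,\mathbf k)$. So $E$ is in the kernel of $\nabla^2W(0)$.

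Let $v$ be orthogonal to $E$ for the form $\nabla^2h(0)$. For $w\in E$ with $|w|\lesssim\sqrt\eta$, Lemma \ref{height} gives
\[
|\partial_vh(w)|\lesssim\eta\,A(v)^{1/2},\qquad-\partial_v^2h(w)\simeq A(v).
\]
By \eqref{F}, $\iint|F'(h)|\gtrsim\kappa$, because $h\ge c+\eta/4$ on a set of area $\gtrsim\eta$. Also $\iint|F''(h)|\lesssim\kappa\eta^{-1}|\log\eta|^2$. Hence in
\[
2\pi\,\nabla^2W(0)[v,v]=\iint F'(h)\,\partial_v^2h+\iint F''(h)\,(\partial_vh)^2
\]
the first term dominates. The sum has a fixed sign and its modulus is $\gtrsim\kappa A(v)\gtrsim\kappa\sqrt\mu\,|v|^2$.

Since $\omega_2-2\omega_1\ge2$, the subspace $\{\theta_1=\theta_2=0\}$ is uniformly transverse to $E$. The lemma follows.
\end{proof}

The last estimate we need on a collision is proved in Section \ref{app2}.

\begin{proposition}\label{high}
If $Z$ is aligned, then $|V_S(\Sc Z)-V_S(Z)|\le\kappa\mu^{-C}\rho^{1/S}$.
\end{proposition}

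\section{Flights and control of the tail}\label{s5}

We propagate small families of states, parametrized by their actions.

\begin{definition}\label{disk}
A \emph{disk} centered at an admissible $J^0$ is a map $J\mapsto Z(J)$, defined for $|J-J^0|\le\kappa^5$, with values in the aligned states. We require that $H=H_0$, $P=P_0$ and $(I_3,\dots,I_n)=J$ at $Z(J)$, and that
\begin{gather}
|Z(J)-Z(J')|_3\le\kappa^{-2}|J-J'|,\label{lip1}\\
\sum_{k>n}k^2|I_k(Z(J))-I_k(Z(J'))|\le\rho^{1/2}|J-J'|.\label{lip2}
\end{gather}
The disk is \emph{sharp} if this holds with $\kappa^4,\kappa^{-3/2},\rho^{2/3}$ in place of $\kappa^5,\kappa^{-2},\rho^{1/2}$.

A disk $Z'$ is \emph{reached from} $Z$ if, for each $J'$, there is $J$ such that the solution of \eqref{gBO} issued from $\Psi(\phi_0^1Z(J))$ passes through a translate of $\Psi(\phi_0^1Z'(J'))$ at a positive time.
\end{definition}

The main result of this section is the following.

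\begin{proposition}\label{step}
There is an exponent $C_1$ with the following property. Let $Z$ be a disk centered at $J^0$, with $\sup V\le\frac34\rho^2$ and $\sup V_S\le\frac12$. Let $J^1$ be admissible, with $|J^1-J^0|\le\kappa\mu^{C_1}$. Then a sharp disk $Z'$ centered at $J^1$ is reached from $Z$, after one free flight of duration $\simeq\kappa^{-10}$ and one collision, and
\[
\sup_{Z'}V\le\sup_ZV+\kappa\rho^{2.02},\qquad\sup_{Z'}V_S\le\sup_ZV_S+\kappa\mu^{-C}\rho^{1/S}.
\]
\end{proposition}

\subsection{Construction of the flights}
Let $Z$ be a disk centered at $J^0$. Let $\nu(J)\in\R^n$ consist of the first $n$ numbers $\nu_k$ at $Z(J)$, and let $R(J)=|\nu(J)^\perp|$. For $b\in\Z^2$ we set
\[
t_b=\frac{4\pi}{R(J^0)^2}\big(b_1(1+I_4^*)+b_2(1+I_5^*)\big).
\]

\begin{lemma}\label{flight}
Let $|b|\le\rho^{-1/3}$ and $\psi\in\R^{n-2}$ with $|\psi|\le\eta/2$. There are $J=J_b(\psi)$, $T\simeq\kappa^{-10}$ and $x$ such that the first $n$ angles of
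\[
Z_b(\psi):=\tau_x\phi_0^TZ(J)
\]
are $(0,0,\psi)$. Denoting by $z_b(\psi)$ the tail of this state, we have:
\begin{enumerate}
\item[(i)] $|J_b(\psi)-J^0|\le\kappa^9$, the map $J_b$ is $O(\kappa^{10})$-Lipschitz, and $z_b$ is $O(\rho_1)$-Lipschitz with values in $\h^3$.
\item[(ii)] If $|t_b|\lesssim1$, then, up to an error $O(\kappa^7)$ in $\h^3$,
\[
z_b(\psi)=\big(e^{i\beta_kt_b+i\epsilon_k}z_0(\psi')_k\big)_{k>n},\qquad\epsilon_k\in\R,\quad|\epsilon_k|\lesssim k^2\big(\rho^{1/6}+|\psi-\psi'|\big).
\]
\item[(iii)] $\Psi(\phi_0^tZ(J))<c$ for $1\le t\le T-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{$\bullet$ Step 1: the frequencies lie almost on a sphere.} By \eqref{nu},
\[
\bar\nu=n-\frac{2P_0}n+\frac2n\sum_{k>n}s_k,\qquad|\nu|^2=\sum_{k\le n}(2k-1)^2-4H_0+4\sum_{k>n}s_k(2k-1-s_k).
\]
By \eqref{lip2}, $\bar\nu$ and $R\simeq1$ are $O(\rho^{1/2})$-Lipschitz on the disk, and $\bar\nu=n-2P_0/n+O(\rho^2)$.

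For a zero tail, $\nu$ is an affine invertible function of $(I_1,\dots,I_n)$. In that case $J\mapsto\nu^\perp/R$ is a local diffeomorphism onto the unit sphere of $\one^\perp$, with uniform bounds. On the disk, $e(J)=\nu(J)^\perp/R(J)$ differs from this diffeomorphism by an $O(\rho^{1/2})$-Lipschitz map.

\medskip
\emph{$\bullet$ Step 2: aiming.} Let $q\in[\kappa^{-10},2\kappa^{-10}]$ be a prime number. For $1\le k<n$, let $d_k$ be an integer closest to $q(1+I_k)/(1+I_7^*)$, where $I_k$ is evaluated at $Z(J^0)$. In particular $d_7=q$. Define $m^0\in\Z^n$ by $m^0_1=0$ and $m^0_{k+1}-m^0_k=d_k$. By \eqref{nu}, $(m^0)^\perp$ is within $O(1)$ of a multiple of $e(J^0)$ of size $\simeq q$. With $(\mathbf e_k)$ the canonical basis, set
\[
m=m^0+\delta m,\qquad\delta m=b_1(\mathbf e_5-\mathbf e_4)+b_2(\mathbf e_6-\mathbf e_5).
\]
Let $\theta(J)\in[-\eta,\eta]^n$ be the angles of $Z(J)$. It suffices to solve
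\begin{equation}\label{aim}
T\nu(J)+x\one=Y,\qquad Y:=2\pi m+\mathrm d(0,0,\psi)-\mathrm d\theta(J).
\end{equation}
This amounts to
\[
e(J)=Y^\perp/|Y^\perp|,\qquad T=|Y^\perp|/R(J),\qquad x=\bar Y-T\bar\nu(J).
\]
The vector $Y^\perp/|Y^\perp|$ is within $O((1+|b|)/q)$ of $e(J^0)$. Its Lipschitz constant is $O(1/q)$ in $\psi$ and, by \eqref{lip1}, $O(\kappa^{-2}\mu^{-1/2}/q)$ in $J$. By Step 1 and the contraction principle, the first equation has a solution $J_b(\psi)$ with
\[
|J_b(\psi)-J^0|\lesssim(1+|b|)/q,\qquad|J_b(\psi)-J_b(\psi')|\lesssim|\psi-\psi'|/q .
\]

\medskip
\emph{$\bullet$ Step 3: the phases of the tail.} The $k$-th mode is rotated by $\Theta_k=T\omega_k+kx$. By \eqref{nu} and \eqref{aim}, for $k>n$,
\begin{equation}\label{Theta}
\Theta_k=n\bar Y+(k^2-n^2)T+(k-n)x-2T\sum_{n<j\le k}s_j .
\end{equation}
When $\psi$ varies and $b$ is fixed, the quantities $Y$, $T$, $x$ and $Ts_j$ ($j>n$) are $O(1)$-Lipschitz, by Step 1 and \eqref{lip2}. So $\Theta_k$ is $O(k^2)$-Lipschitz. Since $|z|_5\le\rho_1$, this and \eqref{lip1} give (i). It also reduces (ii) to the case $\psi=\psi'$.

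We now compare $(b,\psi)$ with $(0,\psi)$. Then $J$ changes by $O(\rho^{-1/3}/q)$. So $R$, $\bar\nu$ and $s_j$ ($j>n$) change by $O(\rho^{1/6}/q)$. Moreover $Y$ changes by $2\pi\delta m+O(\kappa^7)$, and the tail of $Z(J)$ changes by $O(\kappa^7)$. The vector $\delta m$ is orthogonal to $\one$, and
\[
\nu(J^0)\cdot\delta m=2b_1(1+I_4^*)+2b_2(1+I_5^*).
\]
Hence $T$ changes by $t_b+O(\rho^{1/6})$, and $x$ changes by $-(n-2P_0/n)t_b+O(\rho^{1/6})$. By \eqref{Theta}, $\Theta_k$ changes by
\[
\big(k^2-n^2-(k-n)(n-2P_0/n)\big)t_b+O(k^2\rho^{1/6})=\beta_kt_b+O(k^2\rho^{1/6}).
\]
This proves (ii).

\medskip
\emph{$\bullet$ Step 4: no collision during the flight.} For $7\le k<n'$ we have $m_{k+1}-m_k=d_k$. By \eqref{aim}, the angle in \eqref{second} equals $2\pi d_kt/T+O(\eta)$ at time $t\in[0,T]$.

Suppose that (iii) fails at some time $t$. By Lemma \ref{where}, $\|d_kt/T\|_\Z\lesssim\sqrt\eta$ for $7\le k<n'$. Since $q/T\ge1/4$, the case $k=7$ gives $qt/T=j+O(\sqrt\eta)$ for an integer $j$ with $0<j<q$. Therefore $\|jd_k/q\|_\Z\lesssim\sqrt\eta$ for $7\le k<n'$.

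By Dirichlet's theorem there are integers $1\le l\le\eta^{-1/4}$ and $j'\equiv lj\pmod q$ with $|j'|\lesssim q\eta^{1/4}$. Since $q$ is prime, $j'\ne0$. As $|d_k/q-\xi_k|\le1/q$, we get
\[
\max_{8\le k<n'}\|j'\xi_k\|_\Z\lesssim l\sqrt\eta+|j'|/q\lesssim\eta^{1/4}.
\]
On the other hand $q\le2\eta^{-10\bar\alpha}$ and $n'-8\ge100\bar\alpha$. So \eqref{dio} bounds this maximum from below by a constant times $\eta^{1/5}$. This is a contradiction.
\end{proof}

\subsection{Proof of Proposition \ref{step}}
\emph{$\bullet$ Step 1: a new disk for each $b$.} Let $w(\psi,z)$ be the value of $W$ at the state whose first $n$ actions are those of $Z(J^0)$, whose first $n$ angles are $(0,0,\psi)$, and whose tail is $z$. Let $\mathcal B$ be the matrix of Lemma \ref{lens} at $J^0$. For $|z|_1\le2\rho_1$, Proposition \ref{coll} gives
\begin{equation}\label{w}
|\partial_\psi w(0,z)|\le\kappa\mu^{-C}\rho_1,\qquad\|\partial_\psi^2w(\psi,z)+\mathcal B\|\le\kappa\mu^{-C}(|\psi|+\rho_1).
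\end{equation}
Let $\mathcal J_b(\psi)$ be the vector $(I_3,\dots,I_n)$ at $\Sc Z_b(\psi)$. By \eqref{kick} and Lemma \ref{flight}(i),
\begin{equation}\label{Jb}
\mathcal J_b(\psi)=J^0-(\partial_\psi w)(\psi,z_b(\psi))+O(\kappa^2\mu^{-C}),
\end{equation}
and the last term is also $\kappa^2\mu^{-C}$-Lipschitz.

Choose $C_0$ large, then $C_1$ larger, and finally $B$. By \eqref{w}, Lemma \ref{lens} and Lemma \ref{flight}(i), the map $\mathcal B^{-1}(\mathcal J_b-J^0)-\mathrm{id}$ is $\frac12$-Lipschitz on $\{|\psi|\le\mu^{C_0}\}$. At $\psi=0$ its size is at most $\mu^{-C}\rho_1$. So $\mathcal J_b$ has a $\kappa^{-1}\mu^{-C}$-Lipschitz inverse on the ball $|J-J^0|\le2\kappa\mu^{C_1}$. We set
\[
Z'(J)=\Sc Z_b\big(\mathcal J_b^{-1}(J)\big),\qquad|J-J^1|\le\kappa^4 .
\]

By Lemma \ref{flight}(iii) and Proposition \ref{coll}(iii), these states are reached from $Z$, and they satisfy $H=H_0$ and $P=P_0$. Their first $n$ angles are at most $\mu^{C_0}+\kappa\mu^{-C}\le\eta$. The map $Z'$ is Lipschitz with constant $\kappa^{-1}\mu^{-C}\le\kappa^{-3/2}$.

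To estimate the actions of the tail, write $\Delta=\Sc Z_b-Z_b$ and
\[
I_k(\Sc Z_b)=I_k(Z_b)+2\re(\overline{z_{b,k}}\Delta_k)+|\Delta_k|^2 .
\]
In the norm $\sum_{k>n}k^2|\cdot|$, the three terms are Lipschitz in $\psi$ with constants $O(\kappa^{10})$, $\kappa\mu^{-C}\rho_1$ and $\kappa^2\mu^{-C}$. As a function of $J$, their sum has Lipschitz constant $\mu^{-C}\rho_1\le\rho^{2/3}$.

The bound on $V_S$ is Proposition \ref{high}. It remains to choose $b$ so that the bound on $V$ holds. Once this is done, the states $Z'(J)$ are aligned, since $H$ and $P$ determine $I_1$ and $I_2$.

\medskip
\emph{$\bullet$ Step 2: the increment of $V$ is a derivative.} For $|z|_1\le2\rho_1$, let $\hat\psi(z)$ be the solution of $-\partial_\psi w(\psi,z)=J^1-J^0$ in $\{|\psi|\le\mu^{C_0}\}$. It exists by \eqref{w}, and $\|d\hat\psi\|\le\mu^{-C}$. Set
\[
\widetilde w(z)=w(\hat\psi(z),z)+(J^1-J^0)\cdot\hat\psi(z),\qquad G(z)=d\widetilde w(z)\big[(i\beta_kz_k)_k\big].
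\]
Then $d\widetilde w(z)=(d_zw)(\hat\psi(z),z)$. So the first two derivatives of $\widetilde w$ in $\h^1$ are bounded by $\kappa\mu^{-C}$.

Let $\psi=\mathcal J_b^{-1}(J)$ with $|J-J^1|\le\kappa^4$. By \eqref{Jb},
\[
|\psi-\hat\psi(z_b(\psi))|\le\kappa\mu^{-C},\qquad\text{and hence}\qquad|\psi-\hat\psi(0)|\le\mu^{-C}\rho_1 .
\]
By \eqref{kick}, we obtain
\begin{equation}\label{incr}
V(\Sc Z_b(\psi))=V(Z_b(\psi))-G(z_b(\psi))+O(\kappa^2\mu^{-C}).
\end{equation}
The flight conserves $V$, so $V(Z_b(\psi))\le\sup_ZV$.

Write $d\widetilde w(0)[z]=\re\sum\ell_kz_k$, where $|\ell_k|\le\kappa\mu^{-C}k^{3/2}$. Then
\[
G(z)=\re\sum_{k>n}i\beta_k\ell_kz_k+G_2(z).
\]
On $\{|z|_3\le2\rho_1\}$ we have $|G_2|\le\kappa\mu^{-C}\rho_1^2$, and $G_2$ is $\kappa\mu^{-C}\rho_1$-Lipschitz for $|\cdot|_3$.

\medskip
\emph{$\bullet$ Step 3: choice of $b$.} Let $z^\circ=z_0(\hat\psi(0))$ and
\[
\Gamma(t)=G(e^{i\beta t}z^\circ)=\frac d{dt}\widetilde w(e^{i\beta t}z^\circ).
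\]
Since $P_0$ is rational, $t\mapsto e^{i\beta t}$ has a period that depends only on the fixed data. So $\Gamma$ is periodic and has zero mean. Let $t_*$ maximize $\Gamma$ in the first period. Then $\Gamma(t_*)\ge0$, and the mean of $|\Gamma|$ is at most $2\Gamma(t_*)$. The $\beta_k$ are positive and distinct. Looking at the Fourier coefficient of $\Gamma$ at the frequency $\beta_k$, we get
\begin{equation}\label{gain}
a:=\sup_{k>n}|\beta_k\ell_kz_k^\circ|\le4\Gamma(t_*)+\kappa\mu^{-C}\rho_1^2 .
\end{equation}

Set $\delta=\rho^{1/10}$. By Dirichlet's theorem and \eqref{dio}, there is $b'\in\Z^2$ with $|b'|\lesssim\delta^{-1}$ and $\delta^2\lesssim t_{b'}\lesssim\delta$. A suitable multiple $b$ of $b'$ satisfies $|t_b-t_*|\lesssim\delta$ and $|b|\lesssim\delta^{-3}$. In particular $|b|\le\rho^{-1/3}$. We choose this $b$.

By Lemma \ref{flight}(ii), for $\psi$ as in Step 2, $z_b(\psi)$ is within $O(\kappa^7)$ of a sequence $(e^{i\epsilon_k}e^{i\beta_kt_*}z_k^\circ)_k$ with $|\epsilon_k|\lesssim\delta k^2$. We split the linear part of $G$ at $K=\rho^{-1/100}$ and use $|z^\circ|_S\lesssim1$ above $K$. This gives
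\[
|G(z_b(\psi))-\Gamma(t_*)|\lesssim\delta K^3a+\kappa\mu^{-C}\big(K^{5-S}+\delta\rho_1^2+\kappa^7\big).
\]
Here $\delta K^3=\rho^{0.07}$ and $K^{5-S}\le\rho^3$. By \eqref{gain},
\[
G(z_b(\psi))\ge\big(1-O(\rho^{0.07})\big)\Gamma(t_*)-\kappa\mu^{-C}\rho^{2.05}\ge-\kappa\mu^{-C}\rho^{2.05}.
\]
Together with \eqref{incr} and \eqref{par}, this gives the bound on $V$. \qed

\begin{corollary}\label{leg}
Consider a path of admissible vectors of length $\lesssim1$. Let $Z$ be a disk centered at its starting point, with $\sup V\le\frac12\rho^2$ and $\sup V_S\le\frac14$. Then a sharp disk centered at its endpoint is reached from $Z$. On this disk $V\le\frac34\rho^2$, and $\sup V_S$ has increased by at most $\eta$. The time needed is at least $1$, and it is bounded above independently of $Z$.
\end{corollary}

\begin{proof}
Apply Proposition \ref{step} along the path, at least once and at most $\kappa^{-1}\mu^{-C_1-1}$ times. The total increase of $V$ is at most $\mu^{-C}\rho^{2.02}\le\rho^2/4$. That of $V_S$ is at most $\mu^{-C}\rho^{1/S}\le\eta$. Both inequalities hold if $B(S)$ is large enough.
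\end{proof}

\section{Description of the dynamics}\label{s6}

We prove Theorems \ref{thm1} and \ref{thm2} together. The construction is divided into stages, indexed by $i\ge1$.

\subsection{Choice of the parameters and of the nonlinearity}
We make the following choices, in this order.
\begin{itemize}
\item Let $S_i=1000+r+i$ for Theorem \ref{thm1}, and $S_i=1000+r$ for Theorem \ref{thm2}. Let $B_i=\max_{j\le i}B(S_j)$ and $\alpha_i=100B_i^2$.
\item Let $\bar\alpha_i=2\alpha_{i+1}$ for Theorem \ref{thm1}. For Theorem \ref{thm2}, let $p_0=\alpha_1$ and $\bar\alpha_i=p+1$.
\item Let $n_0<n_1<\cdots$ satisfy $n_{i-1}\ge100\bar\alpha_i+8$.
\item Let $c$ be small in terms of $\sigma,r,\eps$, and let $I^*$ be given by Lemma \ref{target}.
\item Let $\eta_1>\eta_2>\cdots$ be powers of $2$, with $\eta_{i+1}\le\eta_i^{10B_i}$. We take $\eta_i$ small enough for Sections \ref{s4} and \ref{s5} to apply, for all $\eta\le\eta_i$, to the data $(S,\bar\alpha,n',n)=(S_i,\bar\alpha_i,n_{i-1},n_i)$.
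\end{itemize}
For the last choice to make sense, \eqref{F} must hold for $\eta\in[\eta_{i+1},\eta_i]$ with constants that do not depend on the sequence $(\eta_j)$. We also need $\kappa=\kappa(\eta)$ to be increasing and to satisfy, on this range,
\begin{equation}\label{kap}
\eta^{\bar\alpha_i}\le\kappa(\eta)\le\eta^{\alpha_i},\qquad\kappa(2\eta)\lesssim\kappa(\eta).
\end{equation}
For Theorem \ref{thm2} this is clear, with $\kappa=\eta^{p+1}$.

For Theorem \ref{thm1}, set $\mathsf L_i=\log(1/\eta_i)$. We require $\mathsf L_1\ge2\alpha_1$ and $\mathsf L_{i+1}\ge2(\mathsf L_i+\alpha_{i+1})$. Fix a smooth nondecreasing function $\chi$, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Define
\[
\mathfrak m(t)=2\alpha_1+2\sum_{i\ge1}(\alpha_{i+1}-\alpha_i)\,\chi\Big(\frac{t-\mathsf L_i}{\alpha_{i+1}}\Big),\qquad\varphi(y)=\exp\Big(-\int_0^{\log(1/y)}\mathfrak m(t)\,dt\Big).
\]
Let $F(c+y)=\varphi(y)$ for $0<y\le5\eta_1$, and $F=0$ below $c$. We cut $F$ off between $c+5\eta_1$ and $c+6\eta_1$, and we set $\kappa=\varphi(\eta)$.

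The derivatives of $\mathfrak m$ are bounded by absolute constants, and $\mathfrak m(t)\lesssim t$ for $t\ge\mathsf L_1/2$. Therefore
\[
|\varphi^{(j)}(y)|\le C_j\,|\log y|^jy^{-j}\varphi(y),\qquad\varphi'(y)=\mathfrak m(\log(1/y))\,\varphi(y)/y ,
\]
where $C_j$ depends only on $j$. We have $\mathfrak m\ge2\alpha_i$ on $[\mathsf L_i/2,\infty)$ and $\mathfrak m\le2\alpha_{i+1}$ on $[0,\mathsf L_{i+1}]$. This gives \eqref{kap}. It also shows that $|\log y|^jy^{-j}\varphi(y)$ is increasing on $(0,5\eta_i]$ when $j\le S_i+10$, which gives \eqref{F}.

Since $\mathfrak m\to\infty$, $F$ is $C^\infty$. Finally $g=F'$ satisfies $\|g\|_{C^r}\le\eps$ if $\eta_1$ is small.

\subsection{One stage}
In stage $i$ we use $S=S_i$, $B=B_i$, $n'=n_{i-1}$ and $n=n_i$. We follow a succession of paths with Corollary \ref{leg}, and then release some modes.

\medskip
\emph{$\bullet$ Deepening the collisions.} For $\eta=\eta_{i+1},2\eta_{i+1},\dots,\eta_i/2$ in turn, we take
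\[
\mu=\eta,\qquad\rho=\eta^{10B^2}+\eta\,\eta_{i+1}^{2B}.
\]
Along the path, $I_k=I_k^*$ for $4\le k\le n$. The action $I_3$ is given by Lemma \ref{three}, with $y$ going from $\eta$ to $2\eta$.

\medskip
\emph{$\bullet$ Emptying a block.} We then take
\[
\eta=\eta_i,\qquad\mu=\eta^{10B},\qquad\rho=\mu^B .
\]
Let $\ell$ go from $1$ to $0$. We keep $I_k=I_k^*$ for $4\le k\le n'$, and set $I_k=\max(\ell^2I_k^*,\mu)$ for $n'<k\le n$. For $I_3$ we take the value that Lemma \ref{three} gives for $y=\eta$ when these last actions are replaced by $\ell^2I_k^*$. Then $M(I^0(J))=c+\eta+O(\sqrt\mu)$, so the path is admissible.

\medskip
All these paths have length $\lesssim1$, and \eqref{par} holds by \eqref{kap}. From one path to the next, $\eta$ is doubled, $\rho$ is at least doubled, and $\kappa$ increases by a bounded factor. So the sharp disk obtained at the end of a path is a disk for the next one, with $V\le\rho^2/2$.

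\medskip
\emph{$\bullet$ Releasing the block.} If $i\ge2$, we restrict the last disk to the parameters with $I_k=\mu$ for $n_{i-1}<k\le n_i$. From then on we count these modes in the tail. The center of the restricted disk is the starting point of the first path of stage $i-1$. For that path $\eta=\eta_i$, $\kappa$ is unchanged, and the new value of $\rho$ is at least $\eta_i^{2B_i+1}$.

The released actions are constant on the restricted disk, so \eqref{lip1} and \eqref{lip2} still hold. The new $V$ is $O(\eta_i^{10B_i})$, hence smaller than half the square of the new $\rho$. Since $S_{i-1}\le S_i$ and $\lambda_k\ge1$ in the tail, $V_S$ increases by at most $O(\eta_i^{10B_i})\le\eta_i$. So stage $i-1$ can start.

Over the whole of stage $i$, $\sup V_S$ increases by at most $3\eta_i$.

\subsection{Proof of Theorems \ref{thm1} and \ref{thm2}}
Let $N\ge1$. We start stage $N$ with the disk $Z(J)=\sqrt{I^0(J)}$, which has zero angles and zero tail. We then run the stages $N,N-1,\dots,1$. Throughout, $V_S\le\sum_i3\eta_i\le6\eta_1$, so Corollary \ref{leg} always applies.

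Following one point of the last disk backward, we get a solution $u^N$ of \eqref{gBO}. We shift time so that it is defined on an interval ending at $t=0$. By Proposition \ref{coll}(i), and for $\eta_1$ small, it has the following properties.
\begin{enumerate}
\item[(a)] Stage $i$ lasts at least $1$. Its duration, and $\|u^N\|_{S_i}$ during this stage, are bounded independently of $N$.
\item[(b)] During stage $i$, $|I_k(u^N)-I_k^*|\le\eta_i$ for $4\le k\le n_{i-1}$.
\item[(c)] $|\Phi(u^N(t))|_\sigma\lesssim_\sigma c$ at all times.
\item[(d)] $|\Phi(u^N(0))|_r\lesssim_rc$, and $I_{n_0+1}(u^N(0))\le I^*_{n_0+1}/2$.
\end{enumerate}
Property (d) holds because, at the end of stage $1$, the modes above $n_0$ have been emptied. Since $c$ is small, (c) and (d) give \eqref{small} for $u^N$.

By (a) and \eqref{energy}, for each $i$ the sequence $(u^N)_{N\ge i}$ is bounded in $\dot H^{S_i}$ during the stages $i,\dots,1$. These stages cover $[-i,0]$. By the equation and the Arzel\`a--Ascoli theorem, a subsequence converges in $C([-i,0];\dot H^{S_i-1})$ for every $i$. The limit $u$ solves \eqref{gBO} on $(-\infty,0]$. It is smooth in the case of Theorem \ref{thm1}, and it is continuous with values in $\dot H^r$ in the case of Theorem \ref{thm2}.

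The bounds \eqref{small} and (d) pass to the limit. By (a) and (b), $I_k(u(t))\to I_k^*$ as $t\to-\infty$ for every $k\ge4$. By Fatou's lemma and Lemma \ref{target}, $|\Phi(u(t))|_s\to\infty$ for $s>\sigma$. Since $\Phi$ maps bounded sets to bounded sets, $\|u(t)\|_s\to\infty$.

Finally we replace $u(t,x)$ by $u(-t,-x)$, which is again a solution. The reflection preserves the Sobolev norms. It also preserves the spectrum of $L_u$, and hence the actions. This gives \eqref{grow}.

In Theorem \ref{thm2}, neither $n_0$ nor $I^*$ depends on $\lambda$. So the last assertion holds with $k=n_0+1$ and $d=I_k^*/2$. \qed

\subsection{Proof of Corollary \ref{cor}}
For $j\ge3$, let $\mathcal O_j$ be the set of the $g\in\mathcal G$ for which some smooth solution of zero average satisfies $\|u(0)\|_j<1/j$ and, at a later time, $\|u(T)\|_{1/2+1/j}>j$. This set is open, because smooth solutions depend continuously on $g$ on compact time intervals.

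The functions vanishing near $0$ are dense in $\mathcal G$. Let $g_0$ be one of them. Apply Theorem \ref{thm1} with $\sigma<1/2+1/j$, $r$ large and $\eps$ small. The solution stays in the region where $g_0=0$, so $g_0+g\in\mathcal O_j$. Hence $\mathcal O_j$ is dense, and $\bigcap_j\mathcal O_j$ is the required set. \qed

\section{Appendix}

\subsection{Proof of Lemma \ref{height}}\label{app1}
We expand the reconstruction formula of \cite{GK}. By Theorem A,
\[
\lambda_k=k+O(\mathfrak a^2),\qquad\varkappa_0=1+O(\mathfrak a^2),\qquad k\varkappa_k=1+O(\mathfrak a^2)\quad(k\ge1).
\]
Set $Y_k=\langle1|f_k\rangle$ and $X_k=-\lambda_kY_k$. Since $\Pi u=-L_u1$, we have $\Pi u=\sum X_kf_k$. For $k\ge1$, $|X_k|+|Y_k|\lesssim a_k$, while $X_0=O(\mathfrak a^2)$.

Let $\mathsf M_{kj}=\langle f_j|e^{ix}f_k\rangle$. This is the matrix of $\Pi(e^{-ix}\,\cdot)$, so the Fourier coefficients of $u$ are $\hat u(l)=\sum_k(\mathsf M^lX)_k\bar Y_k$ for $l\ge0$. Set $\varsigma_{k+1}=\mathsf M_{k,k+1}>0$. Using \eqref{shift} for $j$ and for $k+1$, we get
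\[
\mathsf M_{kj}=\frac{\varsigma_{k+1}\,Y_{k+1}\bar Y_j}{\varkappa_{k+1}(\lambda_j-\lambda_k-1)}\qquad(j\ne k+1).
\]
Here $|\lambda_j-\lambda_k-1|\ge1$, so $|\mathsf M_{kj}|\lesssim a_{k+1}|Y_j|$. Since $\sum_j|\mathsf M_{kj}|^2=1$, the number $\varsigma_{k+1}$ depends only on the actions, and $0\le1-\varsigma_{k+1}\lesssim a_{k+1}^2$.

Write $\mathsf M=\mathsf M_0+\mathsf M_1$, where $\mathsf M_0$ consists of the entries $\varsigma_{k+1}$, and let $\mathsf G=\sum_{l\ge0}\mathsf M_0^l$. The entries of $\mathsf G$ lie in $[0,1]$, and $\mathsf G_{0k}=1+O(\mathfrak a^2)$. Moreover $\mathsf M_1$ has norm $O(\mathfrak a)$ from $\ell^\infty$ to $\ell^1$. Summing the Fourier series at $x=0$ gives the absolutely convergent expansion
\[
h=2\re\sum_{l\ge0}\sum_k\big(\mathsf G(\mathsf M_1\mathsf G)^lX\big)_k\,\bar Y_k .
\]
Each term is a monomial in $Z,\bar Z$ of degree at least $l$, times a real coefficient depending only on the actions. The terms of degree one are $\bar Y_0\mathsf G_{0k}X_k$ and terms containing $X_0$. Therefore
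\[
h=h_0+\sum_k\mathsf c_ka_k\cos\theta_k+\sum_{d\ge2}\ \sum_{k_1,\dots,k_d,\,\pm}\mathsf c_{k,\pm}\,a_{k_1}\cdots a_{k_d}\cos(\pm\theta_{k_1}\pm\dots\pm\theta_{k_d}),
\]
where $h_0=O(\mathfrak a^2)$, $\mathsf c_k=2+O(\mathfrak a^2)$ and $|\mathsf c_{k,\pm}|\le\mathsf C^d$ for an absolute constant $\mathsf C$. All the claims now follow from the inequalities
\[
1-\cos\Big(\sum_{j}\pm\theta_{k_j}\Big)\le d\sum_j(1-\cos\theta_{k_j}),\qquad\Big(\sum_j\pm v_{k_j}\Big)^2\le d\sum_jv_{k_j}^2 .\qquad\qed
\]

\subsection{Proof of Proposition \ref{high}}\label{app2}
Let $v=\Pi u$ and $E(u)=\|L_u^Sv\|_{L^2}^2$. By Theorem A,
\[
E=\sum_{k\ge0}\lambda_k^{2S+2}|\langle1|f_k\rangle|^2=E^{\rm low}+V_S ,
\]
where $E^{\rm low}$ is the sum over $k\le n$. All three quantities depend only on the actions, and $E^{\rm low}$ is smooth on $\h^1$.

Let $Z^\flat$ be the state $Z$ with its tail set to zero. It is aligned, and it is bounded in $\h^{S+1}$. Write $\Delta E=E\circ\Sc-E$, and similarly for the other functions. By Proposition \ref{coll},
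\[
|\Delta V_S(Z^\flat)|\le\kappa^2\mu^{-C},\qquad|\Delta E^{\rm low}(Z)-\Delta E^{\rm low}(Z^\flat)|\le\kappa\mu^{-C}|z|_3 .
\]
By interpolation, $|z|_{S-1}\lesssim\rho^{1/S}$. So it is enough to prove that
\begin{equation}\label{goal}
|\Delta E(Z)-\Delta E(Z^\flat)|\le\kappa\mu^{-C}|z|_{S-1}.
\end{equation}

\emph{$\bullet$ Step 1: remainder terms.} Set
\[
y=D^Sv,\qquad\tilde y=D^{S-1}v,\qquad\gamma=F''(u).
\]
We call an expression $A(u)$ \emph{subordinate} if, on bounded subsets of $\dot H^S$, it is bounded in $H^1$ and Lipschitz from $\|\cdot\|_{S-1}$ to $L^2$. We call it \emph{small} if both bounds are at most $\kappa\mu^{-C}$, and we write $\equiv$ for equality modulo small subordinate expressions.

Products in which no factor carries more than $S-1$ derivatives are subordinate. So are $\Pi(\mathsf b\,\partial_x^j\bar v)$ and $(1-\Pi)(\mathsf b\,\partial_x^jv)$ for $j\le S+1$, when $\mathsf b$ is a smooth function of $v$, $\bar v$ and their first derivatives. Indeed, in these terms the frequency of $\mathsf b$ dominates, so half of the derivatives can be moved onto it.

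A \emph{remainder} is a finite sum of terms $\re\langle A_1|y\rangle$ and $\re\langle A_2|A_3\rangle$, where the $A_j$ are subordinate and $A_1,A_2$ are small. By the duality between $H^1$ and $H^{-1}$, every remainder $\mathcal R$ satisfies, on bounded subsets of $\dot H^S$,
\begin{equation}\label{rem}
|\mathcal R(u)-\mathcal R(u')|\le\kappa\mu^{-C}\|u-u'\|_{S-1}.
\end{equation}

\emph{$\bullet$ Step 2: the derivative of $E$.} Expanding $(D-\Pi u)^Sv$, with $u$ acting by multiplication, gives
\[
\mathsf Y:=L_u^Sv=y+\Pi(\mathsf b\,\tilde y)+\mathsf N(u),\qquad\mathsf b=-Su-v .
\]
Here $\mathsf N$ is a continuous polynomial from $\dot H^{s}$ to $H^{s-S+2}$ for $S-2\le s\le S$.

The Benjamin--Ono flow conserves $E$. So we only need to differentiate along the vector field $\partial_xF'(u)$, which we denote by a dot. By Leibniz's rule and Step 1,
\[
\dot y\equiv\Pi\big(\gamma y_x+(S+1)\gamma_xy\big),\qquad\dot{\tilde y}\equiv\Pi(\gamma\tilde y_x),\qquad\Pi(\dot{\mathsf b}\,\tilde y)\equiv0,\qquad\dot{\mathsf N}\equiv0 .
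\]
Since $\Pi(\gamma\mathsf Y_x)\equiv\Pi(\gamma y_x+\gamma\mathsf b\,\tilde y_x)$, we get
\[
\dot{\mathsf Y}\equiv\Pi(\gamma\mathsf Y_x)+(S+1)\Pi(\gamma_xy).
\]
As $\mathsf Y-y$ is subordinate, an integration by parts yields
\begin{equation}\label{dE}
\frac{dE}{dt}=(2S+1)\langle\gamma_xy|y\rangle+\text{remainder}.
\end{equation}

\emph{$\bullet$ Step 3: the correction.} Let $Q=\re\langle\gamma\tilde y|y\rangle$. Along \eqref{gBO},
\[
\partial_t\tilde y=y_x+i\Pi(f'(u)y)+A
\]
with $A$ subordinate. Since $y=D\tilde y$,
\[
\frac{dQ}{dt}=\re\langle\gamma_t\tilde y|y\rangle+\re\langle\partial_t\tilde y\,|\,2\gamma y-i\gamma_x\tilde y\rangle .
\]
Integrating by parts, each of $\re\langle y_x|2\gamma y\rangle$ and $\re\langle y_x|-i\gamma_x\tilde y\rangle$ equals $-\langle\gamma_xy|y\rangle$ up to a remainder. Since $\re\langle if'(u)y|\gamma y\rangle=0$, we have
\[
\re\langle i\Pi(f'(u)y)|2\gamma y\rangle=-\re\langle i(1-\Pi)(f'(u)y)|2\gamma y\rangle,
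\]
which is a remainder. The other terms are remainders as they stand. Hence
\[
\frac{dQ}{dt}=-2\langle\gamma_xy|y\rangle+\text{remainder}.
\]
With \eqref{dE}, the derivative of $E+(S+\frac12)Q$ is therefore a remainder $\mathcal R$.

Let $u$ and $u^\flat$ be the solutions associated with $Z$ and $Z^\flat$. By Proposition \ref{coll}(iii), $Q$ vanishes at $t=\pm1$ for both. So
\[
\Delta E(Z)-\Delta E(Z^\flat)=\int_{-1}^1\big(\mathcal R(u)-\mathcal R(u^\flat)\big)dt .
\]
By \eqref{energy}, $\|u-u^\flat\|_{S-1}\lesssim|z|_{S-1}$ on $[-1,1]$. Thus \eqref{rem} gives \eqref{goal}. \qed

\begin{thebibliography}{CKSTT}

\bibitem[Arn]{Arn} V. I. Arnold, \emph{Instability of dynamical systems with many degrees of freedom}, Dokl. Akad. Nauk SSSR 156 (1964), 9--12.

\bibitem[BaG]{BaG} D. Bambusi, P. G\'erard, \emph{A Nekhoroshev theorem for some perturbations of the Benjamin--Ono equation with initial data close to finite gap tori}, arXiv:2312.02833.

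\bibitem[BFG]{BFG} J. Bernier, E. Faou, B. Gr\'ebert, \emph{Rational normal forms and stability of small solutions to nonlinear Schr\"odinger equations}, arXiv:1812.11414.

\bibitem[BG]{BG} J. Bernier, B. Gr\'ebert, \emph{Long time dynamics for generalized Korteweg--de Vries and Benjamin--Ono equations}, arXiv:2006.04397.

\bibitem[BGR]{BGR} J. Bernier, B. Gr\'ebert, T. Robert, \emph{Infinite dimensional invariant tori for nonlinear Schr\"odinger equations}, arXiv:2412.11845.

\bibitem[BP]{BP} J. Bernier, M. Procesi, \emph{Lagrangian invariant tori for completely resonant nonlinear Schr\"odinger equations}, arXiv:2610.26044.

\bibitem[Bou96]{Bou96} J. Bourgain, \emph{On the growth in time of higher Sobolev norms of smooth solutions of Hamiltonian PDE}, Int. Math. Res. Not. (1996), no. 6, 277--304.

\bibitem[Bou00]{Bou00} J. Bourgain, \emph{Problems in Hamiltonian PDE's}, Geom. Funct. Anal., Special Volume (2000), Part I, 32--56.

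\bibitem[BK]{BK} J. Bourgain, V. Kaloshin, \emph{On diffusion in high-dimensional Hamiltonian systems}, J. Funct. Anal. 229 (2005), 1--61.

\bibitem[Che]{Che} X. Chen, \emph{Infinite cascades for the defocusing cubic nonlinear Schr\"odinger equation on the square torus}, arXiv:2611.24906.

\bibitem[CKSTT]{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, \emph{Transfer of energy to high frequencies in the cubic defocusing nonlinear Schr\"odinger equation}, Invent. Math. 181 (2010), 39--113.

\bibitem[GG]{GG} P. G\'erard, S. Grellier, \emph{The cubic Szeg\H o equation and Hankel operators}, Ast\'erisque 389 (2017).

\bibitem[GK]{GK} P. G\'erard, T. Kappeler, \emph{On the integrability of the Benjamin--Ono equation on the torus}, Comm. Pure Appl. Math. 74 (2021), 1685--1747; arXiv:1905.01849.

\bibitem[GKT1]{GKT1} P. G\'erard, T. Kappeler, P. Topalov, \emph{Sharp well-posedness results of the Benjamin--Ono equation in $H^s(\T,\R)$ and qualitative properties of its solutions}, Acta Math. 231 (2023), 31--88; arXiv:2004.04857.

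\bibitem[GKT2]{GKT2} P. G\'erard, T. Kappeler, P. Topalov, \emph{On the analyticity of the nonlinear Fourier transform of the Benjamin--Ono equation on $\T$}, arXiv:2109.08988.

\bibitem[GuK]{GuK} G. Huang, S. Kuksin, \emph{KdV equation under periodic boundary conditions and its perturbations}, arXiv:1309.1597.

\bibitem[Han]{Han} Z. Hani, \emph{Long-time instability and unbounded Sobolev orbits for some periodic nonlinear Schr\"odinger equations}, Arch. Ration. Mech. Anal. 211 (2014), 929--964.

\bibitem[HPTV]{HPTV} Z. Hani, B. Pausader, N. Tzvetkov, N. Visciglia, \emph{Modified scattering for the cubic Schr\"odinger equation on product spaces and applications}, Forum Math. Pi 3 (2015), e4.

\bibitem[Hua]{Hua} G. Huang, \emph{Infinite-dimensional invariant tori for generalized Benjamin--Ono equations on the circle}, arXiv:2612.03140.

\bibitem[KL]{KL} V. Kaloshin, M. Levi, \emph{An example of Arnold diffusion for near-integrable Hamiltonians}, Bull. Amer. Math. Soc. 45 (2008), 409--427.

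\bibitem[KLS]{KLS} V. Kaloshin, M. Levi, M. Saprykina, \emph{Arnold diffusion in a pendulum lattice}, Comm. Pure Appl. Math. 67 (2014), 748--775.

\bibitem[Tay]{Tay} M. E. Taylor, \emph{Partial Differential Equations III: Nonlinear Equations}, Applied Mathematical Sciences 117, Springer.

\end{thebibliography}

\end{document}
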